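\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\PP}{\mathbb P}
\newcommand{\cO}{\mathcal O}
\newcommand{\cP}{\mathcal P}
\newcommand{\Mbar}{\overline{\mathcal M}}
\newcommand{\pt}{\mathrm{pt}}
\newcommand{\vir}{\mathrm{vir}}
\DeclareMathOperator{\Mor}{Mor}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\ev}{ev}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\Eff}{Eff}
\DeclareMathOperator{\IG}{IG}
\DeclareMathOperator{\Gr}{Gr}
\DeclareMathOperator{\re}{Re}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[thm]{Remark}
\newtheorem{example}[thm]{Example}

\begin{document}

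\title{Counterexamples to Conjecture $\mathcal O$ come from excess rational curves}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $X$ be a Fano manifold. Conjecture $\cO$ of Galkin, Golyshev and Iritani describes the largest eigenvalues of quantum multiplication by $c_1(X)$. It is known to be false in general, and we give a geometric reason for its failure. For every $X$, each eigenvalue of modulus larger than the conifold value has an asymptotic class supported on the accumulating locus of Manin's conjecture. In particular, the spectral radius is an eigenvalue when this locus is empty. If the rational curves of anticanonical degree at most $\dim X$ through each point move in families of the expected dimension, then Property $\cO$ holds in full. The proofs use volumes of spaces of quasi-maps and Perron--Frobenius theory for effective correspondences.
\end{abstract}
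\maketitle

\section{Introduction}\label{s:intro}

Fix a complex Fano manifold $X$ of dimension $n\ge1$ and index $r$, and write $c_1:=c_1(X)$. This paper relates Conjecture $\cO$ of Galkin, Golyshev and Iritani \cite[Conj.~3.1.2]{GGI} to the dimensions of the spaces of rational curves on $X$. We begin with the statement of the conjecture.

Let $H^\bullet(X)$ be the even cohomology of $X$. Let $\hat c_1$ be the operator of small quantum multiplication by $c_1$ on $H^\bullet(X)$, with all quantum parameters equal to $1$, and let $\delta_0$ be its spectral radius. One says that $X$ has {\em Property $\cO$} if:
\begin{enumerate}
\item $\delta_0$ is a simple root of the characteristic polynomial of $\hat c_1$;
\item every eigenvalue $u$ with $|u|=\delta_0$ satisfies $u^r=\delta_0^r$.
\end{enumerate}
The conjecture asserted this for all Fano manifolds, and it is the standing hypothesis of Gamma Conjecture I.

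Property $\cO$ was proved for $G/P$ by Cheong and Li \cite{ChLi}, and for the odd symplectic Grassmannians by Li, Mihalcea and Shifler \cite{LMS}. It is also known for some other horospherical varieties \cite{BFSS}, for del Pezzo surfaces \cite{HKLY} and for Fano complete intersections (see \cite{Ke}). On the other hand, Galkin, Hu, Iritani, Ke, Li and Su \cite{GHIKLS} found toric counterexamples to Conjecture $\cO$ and to Gamma Conjecture I. They proposed to replace $\delta_0$ by the {\em A-model conifold value}
\[ T:=\limsup_{d\to\infty}|d!\,G_d|^{1/d}, \]
where $G(t)=\sum G_dt^d$ is the quantum period of $X$. Their counterexamples are caused by eigenvalues with $|u|>T$. We explain where such eigenvalues come from, on an arbitrary Fano manifold.

Call an irreducible component of $\Mor(\PP^1,X)$ {\em dominant} if its curves cover a dense subset of $X$. The {\em accumulating locus} $B\subset X$ is the closure of the union of all curves in the non-dominant components. By Lehmann and Tanimoto \cite[Thm.~1.1]{LT}, who rely on Hacon and Jiang \cite{HJ}, it is a proper subset of $X$. More precisely, it lies in the closure of the union of the subvarieties $Y$ with Fujita invariant $a(Y,-K_X)>1$, which must be removed in Manin's conjecture. Our two results are the following.

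\begin{itemize}
\item[(A)] {\em For every Fano manifold, the restriction of the $J$-function to $X\setminus B$ has exponential type $T$. Every eigenvalue $u$ with $|u|>T$ has a nonzero asymptotic class supported on $B$. If $B=\emptyset$, then $\delta_0=T$ and this number is an eigenvalue} (Theorem \ref{thm:A}).
\item[(B)] {\em Suppose that, through each point of $X$, the rational curves of anticanonical degree at most $n$ move in families of the expected dimension. Then $X$ has Property $\cO$} (Theorem \ref{thm:B}).
\end{itemize}

Statement (B) contains the theorems of \cite{ChLi} and \cite{LMS}, and it requires no group action, Schubert basis, Chevalley formula or mirror. Its hypothesis implies $B=\emptyset$. Under the assumption $B=\emptyset$ alone we do not prove that $\delta_0$ is simple, nor condition (2). We also do not identify any asymptotic class with the Gamma class.

To prove (A) we write the coefficients of the $J$-function, away from $B$, as equivariant volumes of cones of quasi-maps. This uses Givental's graph space \cite{Giv}; for $G/P$ such an interpretation is due to Braverman \cite{Bra}. The volumes are computed by successive hyperplane sections, a standard source of positive formulas (see e.g.\ \cite{Knu}). The main new point is that, after attaching one very free curve, {\em all} cohomological components of these volumes are bounded by a single coefficient of the quantum period.

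The use of Perron--Frobenius theory for Property $\cO$ goes back to a remark of Ono \cite[Rmk.~3.1.7]{GGI} and to \cite{ChLi}. Our proof of (B) follows the route of \cite{LMS}: from any class to the point, from the point to the unit, and from the unit to any class. We replace nonnegative matrices by effective cycles on $X\times X$. As in the theory of dynamical degrees \cite{DS}, this controls the non-algebraic classes as well.

\section{Preliminaries}\label{s:prelims}

In this section we fix the notation and prove the estimate behind (A). The degree of a curve always means its anticanonical degree. Curve classes $\beta$ are taken modulo torsion. We write $\Mor_\beta$ and $\Mor_d$ for the schemes of maps $\PP^1\to X$ of class $\beta$ and of degree $d$, and we put $\Mor_d(x):=\{f\in\Mor_d: f(0)=x\}$. A nonconstant map $f$ is {\em free} if $f^*T_X$ is nef, and {\em very free} if $f^*T_X$ is ample. The following facts can be found in \cite[II.1, II.3, IV.3, V.2]{Kol}.

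\begin{itemize}
\item[(R1)] Each component of $\Mor_d$ has dimension at least $n+d$. At a free map $f$, the schemes $\Mor_d$ and $\Mor_d(f(0))$ are smooth of dimensions $n+d$ and $d$. A free map has degree at least $2$.
\item[(R2)] For $d>0$, a component of $\Mor_d$ is dominant if and only if it contains a free map. All rational curves through a very general point are free.
\item[(R3)] Very free maps exist. On a component containing one, the map $f\mapsto(f(0),f(\infty))$ to $X\times X$ is dominant.
\end{itemize}

Put $U:=X\setminus B$. A cohomology class is {\em supported on $B$} if it restricts to zero on $U$. We fix norms on all cohomology groups, and denote the Poincar\'e pairing by $(\ ,\ )$. By Wirtinger's formula, the subvarieties $Y$ of a fixed polarized manifold satisfy
\begin{equation}\label{E:wirt} \|[Y]\|\le C\deg Y \end{equation}
with $C$ independent of $Y$.

\subsection{The quantum differential equation}
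Our references are \cite{Giv,GGI} and \cite[Ch.~10]{CK}. Put $S_0:=\mathrm{id}$, and for $\beta\neq0$ define an operator $S_\beta$ on $H^\bullet(X)$ by
\[ (S_\beta\alpha,\gamma)=\int_{[\Mbar_{0,2}(X,\beta)]^{\vir}}\frac{\ev_1^*\alpha\cdot\ev_2^*\gamma}{1-\psi_2}. \]
For $\tau\in H^2(X)$ the series $\Phi(\tau):=e^\tau\sum_\beta e^{\tau\cdot\beta}S_\beta$ converges and is invertible. It satisfies $\partial_D\Phi=\Phi\circ(D\star_\tau)$ for $D\in H^2(X)$. The $J$-function is
\[ J(\tau):=\Phi(\tau)1=e^\tau\sum_\beta e^{\tau\cdot\beta}J_\beta,\qquad J_0=1,\quad J_\beta=\ev_*\frac{[\Mbar_{0,1}(X,\beta)]^{\vir}}{1-\psi}. \]
The coefficients of the quantum period are $G_d=\sum_{c_1\cdot\beta=d}(J_\beta,\pt)$.

Abbreviate $A:=\hat c_1$, and let $\nu$ be the operator equal to $p$ on $H^{2p}(X)$. By the grading of quantum cohomology, $\Psi(t):=\Phi(c_1\log t)\,t^{-\nu}$ satisfies
\begin{equation}\label{E:qde} \Psi'=\Psi\circ(A-\nu/t). \end{equation}
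Thus the solutions of $y'=-(A-\nu/t)y$ are the functions
\[ y_\gamma(t):=\Psi(t)^{-1}\gamma,\qquad \gamma\in H^\bullet(X). \]
Up to the factor $t^{-n/2}$, these are the flat sections of \cite{GGI} in the variable $z=1/t$.

\begin{defn}
Fix a ray $\arg t=\theta$ and an eigenvalue $u$ of $A$. A nonzero class $\gamma$ is an {\em asymptotic class} for $u$ if $\log\|y_\gamma(t)\|=-\re(ut)+o(|t|)$ as $t\to\infty$ on the ray.
\end{defn}

Suppose that $A$ has a {\em simple rightmost eigenvalue}, that is, a simple eigenvalue whose real part exceeds that of all the others. Its asymptotic class for $\theta=0$ is unique up to a scalar. This is the {\em principal asymptotic class} $A_X$ of \cite{GGI,GHIKLS}.

Let $K\subset H^\bullet(X)$ be the span of the values of $J$. Expanding $J(\tau+c_1\log t)$ at $t=0$ shows that $e^\tau\in K$ for all $\tau$. Hence $K$ contains the subring generated by $H^2(X)$.

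\begin{lemma}\label{lemma:ode} Fix a ray.

(a) There are vectors $v_1(t),\dots,v_p(t)$, polynomial in $t$, which form a basis of $\Psi(t)^{-1}K$ for large $|t|$, and such that each $\Psi(t)v_i(t)$ is an iterated partial derivative of $J$ evaluated at $c_1\log t$.

(b) List the eigenvalues $u_j$ of $A$ with multiplicities. There is a basis $\{\gamma_j\}$ of $H^\bullet(X)$ such that $\gamma_j$ is an asymptotic class for $u_j$, and the basis $\{y_j^\vee(t)\}$ dual to $\{y_{\gamma_j}(t)\}$ satisfies $\log\|y_j^\vee(t)\|=\re(u_jt)+o(|t|)$.

(c) The space $K$ contains linearly independent asymptotic classes, one for each distinct eigenvalue of $A$.
\end{lemma}

\begin{proof}
The small quantum product is polynomial in the functions $e^{\tau\cdot\beta}$. So every derivative of $J$, evaluated at $c_1\log t$, has the form $\Psi(t)v(t)$ with $v$ polynomial. The derivatives of $J$ at $\tau=0$ span $K$. Choose some which form a basis. The corresponding $v_i(t)$ are independent at $t=1$, hence for all but finitely many $t$. This proves (a).

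For the rest we use the classical theory of irregular singular points \cite[\S\S11, 19]{Was}. A formal gauge transformation $\mathrm{id}+O(1/t)$ splits our system over $\C((1/t))$ into blocks $M_u$, indexed by the generalized eigenspaces of $A$. Since $A-u$ is nilpotent on such a space, all exponential factors of $M_u$ have the form $\exp(-ut+o(t))$. By the Hukuhara--Turrittin theorem, any system with rational coefficients has on the ray a fundamental matrix $F(t)t^\Lambda e^{Q(t)}$. Here $F^{\pm1}$ has polynomial growth, $\Lambda$ is constant and commutes with $Q$, and $e^Q$ is the diagonal matrix of exponential factors. This gives (b).

By (a), the functions $y_\gamma$ with $\gamma\in K$ are the solutions of a subsystem defined over $\C(t)$. Its underlying bundle contains the constant section $1$. The generalized eigenspaces of $A$ are ideals of the quantum cohomology ring, so $1$ has a nonzero component in each of them. Therefore the subsystem projects nontrivially to every $M_u$, and it has an exponential factor $\exp(-ut+o(t))$ for every $u$. The Hukuhara--Turrittin theorem for the subsystem gives (c).
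\end{proof}

\subsection{Volumes of spaces of quasi-maps}
Choose $\ell$ such that $L:=-\ell K_X$ is very ample, and embed $X$ in $\PP(V)$ by $L$. Fix a basis of $V$. Also fix the degree $m$ of a very free curve, and put $h:=\ell m$. Let
\[ P_d:=\{g(s)=a_0+a_1s+\dots+a_{\ell d}s^{\ell d}: a_k\in V\}=V_0\oplus\dots\oplus V_{\ell d}. \]
The scheme $\Mor_d$ is locally closed in $\PP(P_d)$. It consists of the $g$ which take values in the affine cone over $X$ and have no base point on $\PP^1$. It is contained in
\[ E_d:=\{[g]\in\PP(P_d): a_0\ne0,\ [a_0]\in X\}, \]
which is the total space of the vector bundle $\bigoplus_{k=1}^{\ell d}V_k\otimes L$ on $X$. The rotation $g(s)\mapsto g(\lambda s)$ is an action of $\C^*$ with weight $k$ on $V_k$.

We use equivariant Chow groups \cite{EG} with rational coefficients, and denote the equivariant parameter by $z$. Let $i$ be the zero section of $E_d$. After inverting $z$, the class of an invariant cycle $Z$ on $E_d$ is the image under $i_*$ of a unique element of $A_*(X)\otimes\Q[z^{\pm1}]$. Setting $z=1$ gives a class $\vol(Z)\in H^\bullet(X)$. If $Z$ is a subvariety, and $\chi$ is a coordinate on $V_k$, $k\geq1$, which does not vanish identically on $Z$, then
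\begin{equation}\label{E:cut1} \vol(Z)=(k+c_1(L))^{-1}\vol(Z\cdot\dv\chi). \end{equation}

In the same way, give $V_k$ the weight $j+k$. An invariant cycle $Y$ on $P_d$ then has a volume $\vol_j(Y)\in\Q$, normalized by $\vol_j(\{0\})=1$. We use $j=h$, and also $j=0$ for cycles on $\bigoplus_{k\ge1}V_k$. The analogue of \eqref{E:cut1} is
\begin{equation}\label{E:cut2} \vol_j(Y)=(j+k)^{-1}\vol_j(Y\cdot\dv\chi). \end{equation}
The cycle $Y\cdot\dv\chi$ is effective, and it is nonzero because $0\in Y$. By induction, every invariant subvariety satisfies
\begin{equation}\label{E:pos} \vol_j(Y)\ge(j+\ell d)^{-\dim Y}>0. \end{equation}

For a dominant component $W$ of $\Mor_d$, let $Z_W$ be its closure in $E_d$. Let $\widehat W\subset P_d$ be the closure of the affine cone over $W$. The following theorem is the key to (A).

\begin{thm}\label{thm:key} There is a constant $C$ such that the following hold for all $d\ge1$.

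(a) If $c_1\cdot\beta=d$, then $J_\beta|_U=\sum_W\vol(Z_W)|_U$, the sum being over the dominant components of $\Mor_\beta$.

(b) We have $G_d\ge0$, and $G_d\ge(\ell d)^{-d}$ if $m$ divides $d$. Moreover,
\[ \sum_W\vol_h(\widehat W)\le h^m\,G_{d+m}, \]
the sum being over the dominant components of $\Mor_d$.

(c) Each dominant component $W$ of $\Mor_d$ satisfies $\|\vol(Z_W)\|\le Cd^C\vol_h(\widehat W)$.

Consequently, after enlarging $C$,
\begin{equation}\label{E:main} \sum_{c_1\cdot\beta=d}\bigl\|J_\beta|_U\bigr\|\le Cd^C\,G_{d+m}. \end{equation}
\end{thm}

Before the proof we recall the {\em graph space} $\mathcal G:=\Mbar_{0,0}(X\times\PP^1,(\beta,1))$. A point of $\mathcal G$ consists of the graph of a map $f$, together with vertical trees of degrees $d_i\ge1$ attached over distinct points $p_i\in\PP^1$. There is an equivariant morphism
\[ \varphi:\mathcal G\to\PP(P_d) \]
which sends this point to $f(s)\prod_i(s-p_i)^{\ell d_i}$, the factor for $p_i=\infty$ being $1$. See \cite{Giv} and \cite[Lemma 2.6]{LLY}.

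\begin{proof}[Proof of Theorem \ref{thm:key}]
We start with (a). The open substack $\mathcal G^\circ:=\varphi^{-1}(E_d)$ consists of the curves with no vertical tree over $0$, and it is proper over $E_d$. Its fixed locus consists of the constant graphs with a tree over $\infty$. This locus is $\Mbar_{0,1}(X,\beta)$, and its virtual normal bundle has Euler class $z(z-\psi)$. Restrict the virtual localization formula \cite{GP} to $\mathcal G^\circ$ and push it forward to $E_d$. We obtain
\[ J_\beta=\vol\bigl(\varphi_*[\mathcal G^\circ]^{\vir}\bigr). \]
The virtual dimension of $\mathcal G^\circ$ is $n+d$.

Let $Q$ be the part of $\varphi(\mathcal G^\circ)$ lying over $U$. A map $f$ with $f(0)\in U$ lies only on dominant components. So for each $d'\ge0$, such maps of degree $d'$ form a family of dimension at most $n+d'$.

Consider now the points of $Q$ which have base points. Such a point is determined by $f$, the $p_i$ and the $d_i$, where $d'=d-\sum d_i$ is the degree of $f$. If $d_i=1$, then $f(p_i)$ lies on a curve of degree $1$, hence in $B$ by (R1) and (R2). The set $f^{-1}(B)$ is finite, so $f$ determines $p_i$ up to finitely many choices. The points in question therefore form a family of dimension at most
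\[ n+d'+\#\{i:d_i\ge2\}<n+d. \]

It follows that $\dim Q\le n+d$, and that the components of dimension $n+d$ are the varieties $Z_W|_U$. Their classes form a basis of $A^{\C^*}_{n+d}(Q)$. Over the generic point of $W$ the map $\varphi$ is an isomorphism onto its image, and $\mathcal G$ is smooth of the expected dimension. So each $Z_W|_U$ has coefficient $1$ in the restriction of $\varphi_*[\mathcal G^\circ]^{\vir}$. This proves (a).

\smallskip
For (b), choose a very general point $x\in U$ and a lift $\tilde x\in V$. The lift identifies the fiber of $E_d$ over $x$ with $\bigoplus_{k\ge1}V_k$. The fiber of each $Z_W$ is generically reduced of pure dimension $d$, and the fiber of $Z_W\setminus W$ has smaller dimension. By (R1) and (R2), $\Mor_d$ is smooth along $\Mor_d(x)$. Thus $\sum_WZ_W$ restricts over $x$ to the reduced closure $Z_d(x)$ of $\Mor_d(x)$, and (a) gives
\[ G_d=\vol_0(Z_d(x)). \]
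If $m$ divides $d$, then $Z_d(x)$ contains multiple covers of very free curves. The first two assertions of (b) now follow from \eqref{E:pos}.

Let $\widehat Z\subset P_{d+m}$ be the closure of $\{c(\tilde x+a):c\in\C^*,\ a\in Z_{d+m}(x)\}$. The function $c$ on $\widehat Z$ is invariant under rotation. Let $Y_0:=\widehat Z\cdot\dv c$. This is an effective cycle of dimension $d+m$ on $\bigoplus_{k\ge1}V_k$, equivariantly rationally equivalent to the fiber $c=1$. Hence
\[ \vol_0(Y_0)=G_{d+m}. \]

We claim that the support of $Y_0$ contains $s^h\widehat W$ for every dominant component $W$ of $\Mor_d$. Let $f\in W$ be general. Then $f$ is free and $f(0)$ is a general point of $X$. By (R3) and (R2), a free curve of degree $m$ joins $x$ to $f(0)$. Attach it to the graph of $f$ as a vertical component over $0$, and mark on it a point $p$ mapping to $(x,0)$. Call the resulting stable map $b$.

The bundle $b^*T_{X\times\PP^1}$ is nef on both components, so $H^1(b^*T_{X\times\PP^1}(-p))=0$. Therefore the node can be smoothed while keeping the image of $p$ fixed. The smoothed curves are graphs of elements of $\Mor_{d+m}(x)$. Applying $\varphi$ shows that $s^hf$ lies in $\widehat Z$, and clearly $c$ vanishes at this point. The claim follows by taking closures.

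Now apply \eqref{E:cut2} repeatedly to the components of $Y_0$, using coordinates on $V_1,\dots,V_{h-1}$, until every piece lies in $s^hP_d$. This writes $G_{d+m}$ as a sum of positive terms, one for each terminal piece. All the coordinates used vanish on $s^h\widehat W$, so some terminal piece $Y$ contains $s^h\widehat W$.

The variety $s^{-h}Y\subset P_d$ is irreducible, and its elements take values in the cone over $X$. It contains $\widehat W$, so its general element has no base point. Since $W$ is a {\em component} of $\Mor_d$, we conclude that $Y=s^h\widehat W$. This piece was reached after $m-n-1$ cuts, each of weight less than $h$. Its term is therefore at least
\[ h^{-m}\vol_0(s^h\widehat W)=h^{-m}\vol_h(\widehat W). \]
Different components $W$ give different terminal pieces, and (b) follows.

\smallskip
Finally we prove (c). Cut $\widehat W$ repeatedly by coordinates on $V_1,\dots,V_{\ell d}$, until every piece lies in $V_0$. All pieces are invariant under both rotation and scaling. After deleting $\{a_0=0\}$ and dividing by scalars, the same process cuts $Z_W$ down to the zero section of $E_d$.

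The terminal pieces other than the origin are cones over subvarieties $Y_i\subset X$. Let $n_i>0$ be their multiplicities, and let $I_i$ be the multiset of indices $k$ used to reach them. By \eqref{E:cut1} and \eqref{E:cut2},
\[ \vol(Z_W)=\sum_i\frac{n_i[Y_i]}{\prod_{k\in I_i}(k+c_1(L))},\qquad
\vol_h(\widehat W)\ge\sum_i\frac{n_i\deg_LY_i}{h^{n+1}\prod_{k\in I_i}(k+h)}. \]
Each coordinate is used at most once on the way to a given piece. So each $k$ occurs at most $\dim V$ times in $I_i$.

Since $c_1(L)$ is nilpotent, there is a constant $C_0\ge1$ such that, for all $k\geq 1$, multiplication by $(k+h)/(k+c_1(L))$ has norm at most $1+C_0/k\le(1+1/k)^{C_0}$. The product of these norms over $I_i$ is at most $(\ell d+1)^{C_0\dim V}$. Comparing the two sums term by term and using \eqref{E:wirt} gives (c).
\end{proof}

\section{The spectrum of $\hat c_1$ for an arbitrary Fano manifold}\label{s:A}

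We now prove the precise form of (A).

\begin{thm}\label{thm:A} Let $X$ be any Fano manifold.

(a) The number $T$ is a positive eigenvalue of $\hat c_1$. Let $I$ be $J$ or any of its iterated partial derivatives. Then on every ray, and for every $\epsilon>0$,
\[ I(c_1\log t)|_U=O\bigl(e^{(T+\epsilon)|t|}\bigr). \]

(b) Let $\gamma\in K$. If $y_\gamma(t)=O(e^{-T'|t|})$ on some ray, for some $T'>T$, then $\gamma$ is supported on $B$.

(c) Let $u_1,\dots,u_q$ be the distinct eigenvalues with $\re(e^{\sqrt{-1}\theta}u_j)>T$. On the ray $\arg t=\theta$ they have linearly independent asymptotic classes supported on $B$. If $H^\bullet(X)$ is generated by divisors, the same holds when the eigenvalues are listed with multiplicities.

(d) If $B=\emptyset$, then $\delta_0=T$. In particular, this holds if $a(Y,-K_X)\le1$ for all subvarieties $Y\subset X$.

(e) Suppose that $\hat c_1$ has a simple rightmost eigenvalue $u$. Then either $u=T$ and $(A_X,\pt)\ne0$, or $u>T$ and $A_X$ is supported on $B$.
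\end{thm}

The first sentence of (a) was conjectured in \cite[\S1.4]{GHIKLS}, and proved there when $X$ has a convenient Laurent polynomial mirror with nonnegative coefficients. It follows from the positivity of the $G_d$. The remaining assertions rest on \eqref{E:main}.

\begin{proof}
By Theorem \ref{thm:key}(b), $T\ge1/(3\ell)>0$. Consider the row vector $w(t):=(\Psi(t)\,\cdot\,,\pt)$. For dimension reasons, $(S_\beta\alpha,\pt)=0$ if $\alpha\in H^{2p}(X)$ and $p>c_1\cdot\beta$. So $w(t)=\sum_{k\ge0}w_kt^k$ is a power series, and \eqref{E:qde} gives $w_k(k+\nu)=w_{k-1}A$. It follows that $\hat w(\zeta):=\sum k!\,w_k\zeta^k$ converges near $0$ and satisfies
\[ \zeta\,\hat w'(\zeta)(1-\zeta A)=\hat w(\zeta)(\zeta A-\nu). \]
The singular points of this system in $\C^*$ are inverses of eigenvalues of $A$. The series $\hat w(\zeta)1=\sum d!\,G_d\zeta^d$ has nonnegative coefficients and radius of convergence $1/T$. By Pringsheim's theorem it is singular at $1/T$. Hence $T$ is an eigenvalue.

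If $I=\partial_{D_1}\cdots\partial_{D_k}J$, then
\[ I(c_1\log t)=t^{c_1}\sum_\beta t^{c_1\cdot\beta}\prod_{i=1}^k(D_i+D_i\cdot\beta)\,J_\beta. \]
For effective $\beta$ we have $|D_i\cdot\beta|=O(c_1\cdot\beta)$, since $c_1$ is ample. Also $G_d=O((T+\epsilon/2)^d/d!)$. The estimate in (a) now follows from \eqref{E:main}.

For (b), write $y_\gamma(t)=\sum_ib_i(t)v_i(t)$ in the basis of Lemma \ref{lemma:ode}(a). By Cramer's rule, $b_i(t)=O(|t|^Ce^{-T'|t|})$ for some $C$. We have
\[ \gamma|_U=\sum_ib_i(t)\,\bigl(\Psi(t)v_i(t)\bigr)|_U. \]
By (a), the right side tends to $0$ along the ray. Thus $\gamma|_U=0$.

Part (c) follows from (b) and Lemma \ref{lemma:ode}(c). If $H^\bullet(X)$ is generated by divisors, then $K=H^\bullet(X)$ and we use Lemma \ref{lemma:ode}(b) instead. If $B=\emptyset$, then no nonzero class is supported on $B$. Applying (c) for all $\theta$ gives $\delta_0\le T$, and (d) follows from (a).

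In (e), the eigenvalue $u$ is real because $A$ is a real operator, and $u\ge T$ by (a). If $u>T$, apply (c) with $\theta=0$. Suppose that $u=T$. In the notation of Lemma \ref{lemma:ode}(b),
\[ G(t)=\sum_j(\gamma_j,\pt)\,\langle y_j^\vee(t),1\rangle. \]
If $(A_X,\pt)=0$, this gives $G(t)=O(e^{T't})$ as $t\to+\infty$, for some $0<T'<T$. Since all coefficients of $G$ are nonnegative, $G_d\le t^{-d}G(t)$. Taking $t=d/T'$ yields $T\le T'$, a contradiction.
\end{proof}

\begin{example}
The counterexamples of \cite{GHIKLS} are the manifolds $X=\PP_{\PP^p}(\cO\oplus\cO(p))$ with $p\ge3$. Let $E$ be the negative section. Its complement is homogeneous, so the curves not contained in $E$ are free. The lines of $E$ have negative intersection with $E$. Hence $B=E$, and Theorem \ref{thm:A} places on $E$ the asymptotic classes of the eigenvalues with $|u|>T$. For even $p\ge4$ this agrees with the formula $A_X=\widehat\Gamma_X\mathrm{Ch}(\cO_E(-p/2))$, obtained in \cite{GHIKLS} by mirror symmetry and mutations.
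\end{example}

\begin{remark}
The numbers $\delta_0$ and $T$ are deformation invariants. So if $\delta_0>T$, for instance if $\delta_0$ is not an eigenvalue, then {\em every} Fano deformation of $X$ contains a subvariety with Fujita invariant greater than $1$.
\end{remark}

\section{Conjecture $\cO$ for Fano manifolds without excess curves}\label{s:B}

\begin{defn}
A Fano manifold $X$ has {\em no excess curves} if $\dim\Mor_d(x)\le d$ for all $x\in X$ and all $1\le d\le n$.
\end{defn}

In this section we prove (B).

\begin{thm}\label{thm:B}
Every Fano manifold with no excess curves satisfies conditions (1) and (2) of \S\ref{s:intro}, with $\delta_0=T$.
\end{thm}

Until the end of the proof, $X$ has no excess curves. The first lemma is the bend-and-break induction used for hypersurfaces by Harris, Roth and Starr \cite{HRS}.

\begin{lemma}\label{lemma:flat}
For all $d,k\ge1$, the fibers of $\ev_1:\Mbar_{0,k}(X,d)\to X$ have dimension at most $d+k-3$. Consequently $\Mbar_{0,k}(X,d)$ has the expected dimension, its virtual class is its fundamental cycle, and $B=\emptyset$.
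\end{lemma}

\begin{proof}
The forgetful maps have one-dimensional fibers, so it suffices to treat $k=1$. We use induction on $d$. Let $F$ be the fiber over $x$. A stable map in $F$ with reducible domain has an unmarked end component, of degree $d_2\ge1$. By stability, the rest is a two-pointed stable map of degree $d_1=d-d_2\ge1$. So the reducible locus of $F$ has dimension at most $(d_1-1)+(d_2-2)=d-3$. The irreducible locus has dimension $\dim\Mor_d(x)-2$. This settles the case $d\le n$.

Let $d>n$, and suppose that a component $M$ of $F$ has dimension at least $d-1\ge n$. The reducible locus is the preimage of a Cartier divisor on the stack of prestable curves. If it met $M$, it would do so in dimension at least $d-2$. So all domains in $M$ are irreducible.

Let $y\neq x$. After rescaling $s$, a map with $f(0)=x$ and $f(\infty)=y$ can be written as $\tilde x+a_1s+\dots+\tilde ys^{\ell d}$, with fixed lifts $\tilde x$ and $\tilde y$. The corresponding two-pointed stable maps thus form a finite quotient of a quasi-affine variety, which contains no complete curve. Hence the map from the universal curve over $M$ to $X$ has finite fibers away from $x$. This gives $\dim M+1\le n$, a contradiction.

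A moduli space of the expected dimension is a local complete intersection, and its virtual class is its fundamental cycle. Finally, we now have $\dim\Mor_d(x)\le d$ for all $d$. By (R1), every component of $\Mor_d$ is dominant.
\end{proof}

From now on we use real coefficients. Put $\omega:=\sum_{j=0}^nc_1^j$ and $\deg\alpha:=(\omega,\alpha)$. Let $\Eff\subset H^\bullet(X)$ be the closed convex cone generated by the classes of subvarieties. Let $\cP\subset\mathrm{End}\,H^\bullet(X)$ be the closed convex cone generated by the subvarieties of $X\times X$, acting as correspondences. Applying \eqref{E:wirt} to $X$ and to $X\times X$ gives
\begin{equation}\label{E:norm} \|\alpha\|\le C\deg\alpha\quad(\alpha\in\Eff),\qquad \|\Gamma\|\le C\deg\Gamma(\omega)\quad(\Gamma\in\cP). \end{equation}

\begin{defn}
An operator $P$ on $H^\bullet(X)$ is {\em positive} if $P\circ\cP\subset\cP$.
\end{defn}

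Sums and products of positive operators are positive. A positive operator lies in $\cP$, because $\cP$ contains the diagonal. It also preserves $\Eff$, as one sees by composing it with $X\times Y$ and evaluating at $\pt$.

Write $A=\sum_{d\ge0}A_d$, where $A_0$ is the cup product with $c_1$ and
\[ A_d\alpha=d\,\ev_{2*}\bigl(\ev_1^*\alpha\cap[\Mbar_{0,2}(X,d)]\bigr)\qquad(d\geq1). \]
The operator $A_d$ raises the complex degree by $1-d$. Let $\Pi$ be the operator $\alpha\mapsto(\int_X\alpha)\,1$.

\begin{lemma}\label{lemma:positive}
(a) Every $A_d$ is positive.

(b) For $k\ge1$ put $\epsilon_k:=(A^k\pt,\pt)$. Then $\epsilon_k\Pi$ and $A^k-\epsilon_k\Pi$ are positive.

(c) We have $\epsilon_k>0$ for all sufficiently large $k\equiv-n\pmod r$.
\end{lemma}

\begin{proof}
The operator $A_0$ is positive because $c_1$ is ample. Let $d\geq1$ and let $\Gamma\subset X\times X$ be a subvariety. The composition $A_d\circ\Gamma$ is $d$ times the push-forward of the refined intersection product on $\Gamma\times_X\Mbar_{0,2}(X,d)$. By Lemma \ref{lemma:flat}, this fiber product has dimension at most $\dim\Gamma+d-1$, which is its expected dimension. So the intersection is proper, and its multiplicities are positive \cite[Prop.~7.1]{Ful}. This proves (a).

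Expand $A^k$ as a sum of words $A_{d_1}\cdots A_{d_k}$. The words with $\sum d_i=k+n$ are those which lower the degree by $n$, so their sum is $\epsilon_k\Pi$. The sum of the other words is $A^k-\epsilon_k\Pi$. This proves (b).

For (c), we first show that $\epsilon_k>0$ if $d:=k+n$ is the degree of a very free curve. Choose general points $x,y\in X$, general $t_1,\dots,t_k\in\C^*$ and general $D_1,\dots,D_k\in|L|$. Consider the stable maps in $\Mbar_{0,k+2}(X,d)$ whose stabilized domain is $(\PP^1;0,\infty,t_1,\dots,t_k)$ and whose markings map to $x,y,D_1,\dots,D_k$. By the splitting axiom, $\ell^k\epsilon_k$ is their virtual number. By Lemma \ref{lemma:flat} and generality, there are finitely many of them, and each counts with a positive multiplicity. It suffices to show that one exists.

Let $W$ be a component of $\Mor_d$ containing a very free curve. Its dimension is $2n+k$. The incidence variety
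\[ \mathcal I:=\{(f,t,D)\in W\times(\C^*)^k\times|L|^k: f(t_i)\in D_i\text{ for all }i\} \]
is irreducible. It maps by $(f(0),f(\infty),t,D)$ to $X\times X\times(\C^*)^k\times|L|^k$, which has the same dimension. We exhibit a nonempty finite fiber.

Start with a general fiber $F_0$ of $W\to X\times X$. By (R3) it is nonempty of pure dimension $k$. For general $t_1$, the map $f\mapsto f(t_1)$ is nonconstant on each component of $F_0$. For general $D_1$, the condition $f(t_1)\in D_1$ then defines a nonempty subset $F_1$ of pure dimension $k-1$. After $k$ such steps we reach a nonempty finite set. So the map from $\mathcal I$ is dominant, and $\epsilon_k>0$.

It remains to see that every large multiple of $r$ is the degree of a very free curve. Since $B=\emptyset$, every rational curve deforms to a free one. A free curve and a very free curve can be deformed to meet, and their union smooths to a very free curve. Hence the set of degrees of very free curves is stable under adding the degree of any rational curve.

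Now we use two theorems on smooth projective rationally connected complex varieties. The group $H_2(X,\Z)$ is generated by classes of algebraic curves \cite{HW} (see also \cite{TX}), and the Chow group of one-cycles is generated by rational curves \cite{TZ}. So the degrees of rational curves have greatest common divisor $r$, and the semigroup they generate contains all large multiples of $r$.
\end{proof}

\begin{remark}
The results of \cite{HW,TX,TZ} are used only in the last paragraph, and they are not needed if $X$ contains a rational curve of degree $r$.
\end{remark}

\begin{proof}[Proof of Theorem \ref{thm:B}]
The argument is modeled on Doeblin's minorization for Markov chains. For $a\in\Z/r$, let $H_a$ be the sum of the $H^{2j}(X)$ with $j\equiv a$, and let $\omega_a$ be the component of $\omega$ in $H_a$. Then $AH_a\subset H_{a+1}$. Since $r\le n+1$, we have $\deg\omega_a>0$ for every $a$. Put
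\[ D:=\sum_{\substack{0\le i,j\le n\\ i+j\equiv n\ (\mathrm{mod}\ r)}}A_0^i\,\Pi\,A_0^j. \]
Then $D\alpha=(\deg\alpha)\,\omega_a$ for $\alpha\in H_a$.

Let $M$ be a large multiple of $r$. For each pair $(i,j)$ in this sum, put $k:=M-i-j$. By Lemma \ref{lemma:positive}, $\epsilon_k>0$ and the operator
\begin{align*}
A^M-\epsilon_kA_0^i\Pi A_0^j={}&(A^i-A_0^i)A^{k+j}+A_0^i(A^k-\epsilon_k\Pi)A^j\\
&+A_0^i(\epsilon_k\Pi)(A^j-A_0^j)
\end{align*}
is positive. Averaging over the pairs, we obtain
\begin{equation}\label{E:doeblin} A^M=R+\epsilon D \end{equation}
with $\epsilon>0$ and $R$ positive. Note that $R$ preserves each $H_a$.

Next we bound the spectral radius of $R$. Let $N$ be the span of $\Eff$. By \eqref{E:norm} the cone $\Eff$ contains no line, and it is preserved by $A$. The Perron--Frobenius theorem for cones \cite[Ch.~1, Thm.~3.2]{BP} gives a number $\rho\ge0$ and a nonzero linear form $\phi$ on $N$, nonnegative on $\Eff$, with $\phi\circ A=\rho\phi$.

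Every subvariety of codimension $j$ is a component of a proper intersection of $j$ pluri-anticanonical divisors. So if $\phi(\omega_a)=0$, then $\phi$ vanishes on $N\cap H_a$. Hence $\phi(\omega_b)>0$ for some $b$, and applying \eqref{E:doeblin} to $\omega_b$ shows that $\rho>0$. If $\phi$ vanished on some $N\cap H_a$, then $\phi=\rho^{-1}\phi\circ A$ would vanish on $N\cap H_{a-1}$, and by iteration on all of $N$. Therefore $\phi(\omega_a)>0$ for all $a$.

It follows that there are constants $c,C>0$ with $\phi(D\alpha)\ge c\deg\alpha$ and $\phi(\alpha)\le C\deg\alpha$ for $\alpha\in\Eff$. By \eqref{E:doeblin}, every $\alpha\in\Eff$ satisfies
\[ \rho^M\phi(\alpha)\ge\epsilon c\deg\alpha,\qquad 0\le\phi(R\alpha)\le\sigma\phi(\alpha), \]
where $\sigma:=\rho^M-\epsilon c/C$. Since $R^k\in\cP$, the second inequality in \eqref{E:norm} gives
\[ \|R^k\|=O\bigl(\deg R^k\omega\bigr)=O\bigl(\phi(R^k\omega)\bigr)=O(\sigma^k). \]
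Thus $R$ has spectral radius at most $\sigma<\rho^M$ on all of $H^\bullet(X)$, and not only on $N$.

On $H_a$ the operator $D$ has rank one. So for complex $\lambda$ with $|\lambda|>\sigma$,
\[ \det(\lambda-A^M|_{H_a})=\det(\lambda-R|_{H_a})\,(1-f_a(\lambda)), \]
where
\[ f_a(\lambda):=\epsilon\sum_{k\ge0}\deg(R^k\omega_a)\,\lambda^{-k-1}. \]
The coefficients of $f_a$ are nonnegative, and the first one is positive. The form $\phi$ is nonzero on $N\cap H_a$, so $\rho^M$ is an eigenvalue of $A^M|_{H_a}$. Hence $f_a(\rho^M)=1$.

This root is simple, because $f_a'(\rho^M)<0$. If $|\lambda|\ge\rho^M$ and $\lambda\ne\rho^M$, a termwise comparison gives $\re f_a(\lambda)<1$. So $A^M$ has on each $H_a$ exactly one eigenvalue of modulus at least $\rho^M$. Therefore $A$ has exactly $r$ eigenvalues of modulus at least $\rho$, counted with multiplicities.

One of them is $\rho$. For an $r$-th root of unity $\zeta$, the operator equal to $\zeta^a$ on $H_a$ conjugates $A$ to $\zeta A$. So these $r$ eigenvalues are the numbers $\zeta\rho$, and each is simple. This proves Property $\cO$. The equality $\delta_0=T$ follows from Lemma \ref{lemma:flat} and Theorem \ref{thm:A}(d).
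\end{proof}

\begin{example}
Suppose that a connected algebraic group acts on $X$ with finitely many orbits, and that each orbit closure $Y$ is smooth with $\det N_{Y/X}$ nef. Then $X$ has no excess curves. Indeed, the general member $f$ of a component of $\Mor_d(x)$ lies in some orbit closure $Y$ and meets its open orbit. So $f$ is free in $Y$, and the component has dimension at most $\deg f^*T_Y\le d$.

This covers all $G/P$. It also covers $\IG(k,2p+1)$ for $2\le k\le p$. The closed orbit is $\IG(k-1,2p)$ \cite{Mih}, and both varieties have index $2p+2-k$ for the Pl\"ucker polarization. So the determinant of the normal bundle is trivial.
\end{example}

\begin{example}
If $r>n/2$, then only the degree $d=r$ has to be checked. Thus Property $\cO$ holds as soon as the lines through each point form a family of dimension at most $r-2$. By deformation invariance, it is enough to check this on one member of the deformation family of $X$.
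\end{example}

\end{document}
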